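\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ku}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\toba}{\mathscr B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ss}{\mathcal S}
\newcommand{\ydk}{{}^{K}_{K}\mathcal{YD}}
\newcommand{\GK}{\operatorname{GK-dim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
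\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\depth}{\operatorname{depth}}

\begin{document}
\title[Integrality of the GK-dimension]
{Integrality of the GK-dimension of pre-Nichols algebras and of Hopf algebras
over their Hopf coradical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gelfand--Kirillov dimension of an affine Hopf algebra, when finite,
differs by an integer from that of the subalgebra generated by its coradical.
The field is arbitrary. In particular, every pointed Hopf algebra has integer or
infinite GK-dimension. The main step concerns affine connected graded braided
Hopf algebras of finite GK-dimension, such as pre-Nichols algebras, over a group
or over a Hopf algebra of subexponential growth. We show that they are finitely
presented and grow exactly like $n^d$, where $d$ is their depth.
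The proof uses no root systems, PBW bases or classification results.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\ku$ be a field, and write $\GK$ for the Gelfand--Kirillov dimension \cite{KL}.
Every real number $\geq 2$ is the $\GK$ of an affine algebra. Hopf algebras are expected
to be much more rigid, and one of the basic problems in their classification is the
following; see \cite{Zh,BG} for the context.

\begin{question}\label{q:integer}
Is the $\GK$ of a Hopf algebra always an integer or infinite?
\end{question}

For group algebras the answer is positive, by the theorem of Gromov \cite{Gr} and the
formula of Bass and Guivarc'h \cite{Ba,Gui}. It is positive for commutative Hopf algebras,
and Zhuang \cite{Zh} settled the case of connected Hopf algebras in characteristic $0$.

The lifting method divides the study of a Hopf algebra $H$ in two parts.
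The first is the \emph{Hopf coradical} $K$, the subalgebra generated by the coradical
\cite{ACu}. It is a group algebra when $H$ is pointed. The second is a connected graded
Hopf algebra $R$ in the category $\ydk$ of Yetter--Drinfeld modules. The basic
examples of such $R$ are the Nichols algebra $\toba(V)$ of $V\in\ydk$, the pre-Nichols algebras
$T(V)\twoheadrightarrow R\twoheadrightarrow\toba(V)$, and the post-Nichols algebras
$\toba(V)\hookrightarrow R\hookrightarrow T^c(V)$.

Andruskiewitsch and Sanmarco \cite{AS} began the determination of the pre-Nichols algebras
of finite $\GK$. For braidings of diagonal type in characteristic $0$ this was continued in
\cite{ACS1,ACS2,ACa}. It rests on the finiteness of the root system \cite{AGI} and on
the list in \cite{He}. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} deduced
noetherianity for a large class of pointed Hopf algebras of diagonal type, and conjectured
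that affine post-Nichols algebras of finite $\GK$ are always noetherian.
In these works the growth of $R$ is read off from a PBW basis. No such basis is available
for a general group, let alone for a general $K$. Here we compute the growth of $R$
homologically, and so dispose of the second part of the lifting method in
Question \ref{q:integer}.

\subsection{The main results}
The field $\ku$ is arbitrary, and all antipodes are assumed bijective.

\subsubsection{Braided Hopf algebras}
We call a finite-dimensional $V\in\ydk$ \emph{tame} if the largest dimension of a
composition factor of the $K$-comodule $V^{\ot n}$ is $\exp(o(n))$.
Every finite-dimensional $V$ is tame when $K$ is pointed, for instance the algebra of any group.
The same holds when $K$ has finite $\GK$, or just subexponential growth. Indeed,
if $C$ is the coefficient coalgebra of $V$, the composition factors in question have dimension
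at most $\dim C^n$.

The \emph{depth} of a connected graded algebra $R$ is the least $i$ with $\Ext^i_R(\ku,R)\neq0$.

\begin{theorem}\label{thm:braided}
Let $R=\bigoplus_{n\geq0}R_n$ be a connected graded Hopf algebra in $\ydk$, generated by
a tame graded Yetter--Drinfeld submodule. Assume that $\GK R<\infty$.
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item\label{item:growth} The depth $d$ of $R$ is finite, and there is $C>0$ such that
\[
C^{-1}n^d\leq\dim(R_0\oplus\dots\oplus R_n)\leq Cn^d,\qquad n\geq1.
\]
In particular $\GK R=d$ is an integer.
\item\label{item:FP} $\dim\Tor^R_i(\ku,\ku)<\infty$ for all $i$. In particular $R$ is finitely presented.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:nichols}
Let $V\in\ydk$ be tame. Then $\toba(V)$ and all pre-Nichols and post-Nichols algebras
of $V$ in $\ydk$ have integer or infinite $\GK$. The pre-Nichols algebras of finite $\GK$
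are finitely presented.
\end{cor}

Both statements are proved in \S\ref{subsec:proof}.

\subsubsection{Hopf algebras}

\begin{theorem}\label{thm:hopf}
Let $H$ be an affine Hopf algebra of finite $\GK$, with Hopf coradical $K$. Then $K$ is affine and
\[
\GK H-\GK K\in\N_0.
\]
\end{theorem}

Thus for affine Hopf algebras Question \ref{q:integer} reduces to those generated by their coradical.

\begin{cor}\label{cor:pointed}
Let $H$ be a Hopf algebra, not necessarily affine. If $H$ is pointed, or if its Hopf coradical is
finite-dimensional or commutative, then $\GK H\in\N_0\cup\{\infty\}$.
\end{cor}

These two results are proved in Section \ref{sec:hopf}. We do not answer Question
\ref{q:integer} for Hopf algebras generated by their coradical, nor do we prove
noetherianity; see Section \ref{sec:open}.

\subsubsection{The method}
We truncate the bar resolution of $\ku$ at internal degree $n$, and study cohomology classes
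with values in $R$ that persist over a long range of $n$. Polynomial growth forces such classes to
exist (Proposition \ref{prop:lower}), and a persistent $d$-class bounds the growth by $n^d$
(Proposition \ref{prop:upper}). For the least possible $d$, a class extends from $n$ to $2n$ unless
the growth function jumps by a power of $n$ at that scale (Proposition \ref{prop:extension}).
Finite $\GK$ does not by itself forbid such jumps. We exclude them by a normal families argument
(Proposition \ref{prop:calm}), based on the fact that the Hilbert series has no zeros in the unit
disc (Proposition \ref{prop:zero-free}).

Several steps have classical models. The truncated resolutions play the role of Rips complexes.
Proposition \ref{prop:nerve} imitates the nerve of a covering by random balls, and is used in the spirit of
Kleiner's proof of Gromov's theorem \cite{Kl}. Lemma \ref{lem:socle} is a linear version of Ruzsa's
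triangle inequality, and Lemma \ref{lem:milnor} of an argument of Milnor \cite{Mi}.
The cyclic trace in Section \ref{sec:zeros} follows Atiyah's construction of the Adams operations
\cite{At}. For cocommutative graded Hopf algebras, the interplay of depth and polynomial growth
was studied by F\'elix, Halperin and Thomas \cite{FHT}.

\section{Preliminaries}

\subsection{Conventions}
The Hilbert series of a graded vector space $X$ is $h_X(t)$. For $u\in\mathbb R$ we put
$X_{>u}=\bigoplus_{n>u}X_n$ and $X_{\leq u}=X/X_{>u}$. Shifts are given by $X(e)_n=X_{n+e}$.
The word \emph{degree} refers to this internal grading. Complexes are indexed homologically,
and $X[i]$ is the module $X$ placed in position $i$. We write $\Ext^i(X,Y)_e$ for the component
of degree $e$ of the graded $\Ext$.

Until the end of Section \ref{sec:growth}, $R$ is as in Theorem \ref{thm:braided}.
It is generated by a tame $V\subset R_1\oplus\dots\oplus R_g$. We put
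\[
R_+=R_{>0},\qquad h=h_R,\qquad r(u)=\dim R_{\leq u},
\]
and fix $D$ with $r(u)\leq(u+2)^D$ for $u\geq0$.
Let $\cD$ be the derived category of graded left $R$-modules, with morphisms of degree $0$.
If $W$ is a bounded complex of free modules generated in degrees $\leq u$, and the homology
of $Y$ lives in degrees $>u$, then
\begin{equation}\label{eq:orthogonal}
\Hom_{\cD}(W,Y)=0.
\end{equation}

\subsection{Tensor products}
Let $\cH=R\#K$ be the bosonization, graded with $K$ in degree $0$. Then $R\simeq\cH/\cH K^+$ is a left
$\cH$-module. Since $\Delta_{\cH}(R)\subset\cH\ot R$, the tensor product of an $\cH$-module and an
$R$-module is an $R$-module. If $X$ is a graded left (respectively right) $\cH$-module, then
\begin{equation}\label{eq:free}
X\ot R\text{ is a free left (respectively right) $R$-module on }X\ot1.
\end{equation}
Indeed, the action maps have inverses $x\ot y\mapsto y_{(2)}\ot\Ss^{-1}(y_{(1)})x$ and
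$x\ot y\mapsto x\Ss(y_{(1)})\ot y_{(2)}$.

Let $L$ be a finite-dimensional graded left $\cH$-module, and let $L^\vee$ be its dual, with
coevaluation $\ku\to L^\vee\ot L$. The exact functor $L\ot-$ preserves free modules and has right
adjoint $L^\vee\ot-$. Hence, naturally in $Z$,
\begin{equation}\label{eq:adjunction}
\Ext^i_R(L,Z)\simeq\Ext^i_R(\ku,L^\vee\ot Z).
\end{equation}
If $L$ lives in degrees $[0,s]$, we also have
\begin{equation}\label{eq:sandwich}
L^\vee\ot Z_{>u+s}\subset(L^\vee\ot Z)_{>u}\subset L^\vee\ot Z_{>u}.
\end{equation}

We give $R^{\ot j}$ the braided tensor product algebra structure, and denote by
$\Delta\colon R\to R^{\ot j}$ the iterated comultiplication. The degree in the $l$-th tensor
factor is written $\deg_l$.

\begin{lemma}\label{lem:triangular}
Let $X=X_1\ot\dots\ot X_j$, where each $X_l$ is $R$ or $R_{>a}$, and $X_i=R$. Let $X^0$ be the part of
$X$ where $\deg_i=0$. The maps
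\[
R\ot X^0\to X,\ x\ot y\mapsto\Delta(x)y,\qquad X^0\ot R\to X,\ y\ot x\mapsto y\Delta(x)
\]
are bijective, and their inverses do not lower $\deg_l$ for any $l\neq i$.
\end{lemma}

\begin{proof}
The element $\Delta(x)$ is $x$ placed in the $i$-th factor, plus terms with $\sum_{l\neq i}\deg_l>0$.
So each map is $\psi_0+\psi_1$. Here $\psi_0$ is given by braidings, hence is bijective, and
preserves $\deg_l$ for $l\neq i$. The map $\psi_1$ lowers none of these degrees and raises their sum.
In each total degree the inverse is a finite geometric series.
\end{proof}

For $a\geq0$ and $j\geq0$, the $j$-th tensor power of $R_{>a}\hookrightarrow R$ is a resolution
\begin{equation}\label{eq:koszul}
0\to Z_j\to\dots\to Z_0\to M\to0,\qquad M=(R_{\leq a})^{\ot j},\quad Z_j=(R_{>a})^{\ot j},
\end{equation}
of the $\cH$-module $M$. By Lemma \ref{lem:triangular}, the $Z_i$ with $i<j$ are free $R$-modules,
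generated in degrees $\geq0$.

\subsection{Truncated resolutions}
Let $L$ be a finite-dimensional $R$-module in degrees $\geq0$. In the bar resolution
$R\ot R_+^{\ot\bullet}\ot L$, let $P^u_L$ be the subcomplex generated by the free generators of
degree $\leq u$. It is a bounded complex of finitely generated free modules. The map $P_L^u\to L$ is a
quasi-isomorphism in degrees $\leq u$, and
\begin{equation}\label{eq:truncation}
\Hom_{\cD}(P^u_L,Z[i])=\Ext^i_R(L,Z_{\leq u})_0,
\end{equation}
since the two sides are computed by the same cochains.

We write $P^u=P^u_\ku$ and $I^u=\ker(P^u\to\ku)$. These are complexes of $\cH$-modules.
For $u\geq g$ we have $H_0(P^u)=\ku$. Thus $H_0(I^u)=0$, and $H_i(I^u)=H_i(P^u)$ for $i\geq1$. Put
\[
E^i_u(e)=\Hom_{\cD}(P^u,R(e)[i])=\Ext^i_R(\ku,R_{\leq u+e})_e.
\]
As $u$ varies these form an inverse system under restriction. Its limit is $\Ext^i_R(\ku,R)_e$,
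because the spaces of cochains are finite-dimensional.

\begin{definition}
Let $1\leq n\leq N$. We say that \emph{an $i$-class persists on $[n,N]$} if
$E^i_N(e)\to E^i_n(e)$ is non-zero for some $e\leq n$.
We say that $(V_i)$ holds if there is $C\geq1$ such that no $i$-class persists on any interval $[n,Cn]$.
\end{definition}

Persistence passes to subintervals, and $(V_i)$ implies $\Ext^i_R(\ku,R)=0$.

\begin{lemma}\label{lem:VL}
If $(V_i)$ holds, there is $C'\geq1$ with the following property. For $s\geq1$, $e\leq s$, and any
finite-dimensional $\cH$-module $L$ in degrees $[0,s]$, every morphism $P^{C's}_L\to R(e)[i]$
vanishes on $P^s_L$.
\end{lemma}

\begin{proof}
By \eqref{eq:free}, $F=L^\vee\ot R(e)$ is a sum of modules $R(e')$ with $e'\leq2s$.
Take $C'=2C+1$. By \eqref{eq:adjunction}, \eqref{eq:sandwich} and \eqref{eq:truncation},
the restriction factors through
$\Ext^i_R(\ku,F_{\leq2Cs})_0\to\Ext^i_R(\ku,F_{\leq2s})_0$, which is zero.
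\end{proof}

\section{Zeros of the Hilbert series}\label{sec:zeros}

This is the only section where tameness is used directly.

\begin{lemma}\label{lem:tame}
The composition factors of $V^{\ot n}$ in $\ydk$ have dimension $\exp(o(n))$.
\end{lemma}

\begin{proof}
Let $W=V^*\ot V$. The braid group acts diagonally on $W^{\ot n}=(V^{\ot n})^*\ot V^{\ot n}$. The
coinvariants $B_n$ form a graded quotient $B$ of $T(W)$, the FRT algebra. The dual of $B_n$ is
the centralizer of the braid group in $\operatorname{End}V^{\ot n}$, which contains the operators given
by the action and the coaction of $K$. A simple Yetter--Drinfeld subquotient is cyclic over the algebra
generated by these operators, so its dimension is at most $\dim B_n$.

Fix $a$. Let $(X_i)$ be a composition series of the comodule $X=V^{\ot a}$, with factors of dimension
$\leq u$. We have $c(X_i\ot X)=X\ot X_i$. Hence, for $U=X_i^\perp\ot X_l$, the braid exchanging the two
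blocks of $a$ strands maps $U\ot W^{\ot a}$ onto $W^{\ot a}\ot U$. Sums of these subspaces give a flag
$0=U_0\subset\dots\subset U_\nu=B_a$ with
\[
\dim U_k/U_{k-1}\leq u^2,\qquad U_kB_a=B_aU_k.
\]
Choose complements $U_k=U_{k-1}\oplus U'_k$. If $l<k$, then $U'_kU'_l\subset U_lB_a$. By
lexicographic induction, $B_{as}$ is spanned by the products $U'_{k_1}\cdots U'_{k_s}$ with
$k_1\leq\dots\leq k_s$. So $\dim B_{as}\leq(s+1)^\nu u^{2s}$, and $\lim(\dim B_n)^{1/n}\leq u^{2/a}$.
By tameness the last bound tends to $1$ as $a\to\infty$.
\end{proof}

\begin{prop}\label{prop:zero-free}
$h(t)\neq0$ for all complex $t$ with $|t|<1$.
\end{prop}

\begin{proof}
We work with $\N_0$-graded Yetter--Drinfeld modules over $\cH$ of polynomial growth.
One of them is $R=\cH/\cH K^+$, with the coaction induced by
$x\mapsto x_{(1)}\Ss(x_{(3)})\ot x_{(2)}$. It has the submodule $R_+$, with quotient the unit object $\ku$.

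Fix a prime $\ell\neq\operatorname{char}\ku$ and a primitive $\ell$-th root of unity $\zeta\in\overline\ku$.
Choose a homomorphism $\chi$ from $\overline\ku^\times$ to the complex unit circle with $\chi(\zeta)\neq1$.
For an automorphism $\tau$ of a finite-dimensional space, let $\tr_\chi\tau$ be the sum of the values of
$\chi$ on its eigenvalues, with multiplicities. Put
\[
\psi_X(t)=\sum_n\tr_\chi\big(\tau\,|\,(X^{\ot\ell})_n\big)t^n,\qquad
\tau=c_{X,X^{\ot(\ell-1)}}.
\]
Then $\psi_\ku=1$ and $|\psi_X(t)|\leq h_X(|t|)^\ell$. We need two more properties.

\emph{First, $\psi$ is additive on exact sequences $0\to X'\to X\to X''\to0$.}
The induced filtration of $X^{\ot\ell}$ is $\tau$-stable. Its associated graded object is the sum of all words of
length $\ell$ in $X'$ and $X''$. The non-constant words are permuted by $\tau$ in orbits of length $\ell$.
On the sum over such an orbit $\tau$ is conjugate to $\zeta\tau$, so $\tr_\chi\tau=0$ there.

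\emph{Second, $\psi_{X\ot R}$ vanishes at the zeros of $h$.}
By \eqref{eq:free}, $F=(X\ot R)^{\ot\ell}$ is $R$-free, and $\tau$ is $R$-linear. The filtration by the
$R_{>n}F$ gives $\psi_{X\ot R}=h\cdot\sum_n\tr_\chi(\tau|(F/R_+F)_n)t^n$. The last series converges for $|t|<1$.

Suppose now that $h(t_0)=0$ and $\rho=|t_0|<1$. The exact sequences
$0\to R_+^{\ot(s+1)}\to R_+^{\ot s}\ot R\to R_+^{\ot s}\to0$ show that $X=R_+^{\ot s}$ satisfies
$\psi_X(t_0)=(-1)^s$.

The lowest non-zero component of a graded Yetter--Drinfeld module over $\cH$ is an object of $\ydk$.
If $Y$ is a simple subobject of that component, then $RY$ is a Yetter--Drinfeld submodule over $\cH$.
So $X$ has an exhaustive filtration, finite in each degree, with factors $L_\nu=RY_\nu$. Here $Y_\nu$ has
some degree $a\geq s$ and is a composition factor of $V^{\ot b}$ for some $b\leq a$. By Lemma \ref{lem:tame}
we can fix $s$ so large that
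\[
h_{L_\nu}(\rho)\leq\dim Y_\nu\cdot\rho^ah(\rho)\leq\tfrac12\qquad\text{for all }\nu.
\]
Then $1=|\psi_X(t_0)|\leq\sum_\nu h_{L_\nu}(\rho)^\ell\leq2^{1-\ell}h_X(\rho)$.
This is false for large $\ell$.
\end{proof}

\section{Extension of cohomology classes}

\subsection{Homology of the truncated resolutions}

\begin{prop}\label{prop:nerve}
Let $j,k\in\N$, $m\geq1$, $0<t<1$, and $p=h_{R_{\leq m}}(t)/h(t)$. The image $L$ of
$H_k(P^m)\to H_k(P^{2^{k+2}m})$ satisfies
\[
h_L(t)\leq j^{k+1}+(1-p)^jh(t)^{k+1}.
\]
\end{prop}

\begin{proof}
Call $h_X(t)$ the \emph{size} of a graded space $X$, and write $h=h(t)$.
By Lemma \ref{lem:triangular}, $A=R^{\ot j}$ is a free right $R$-module via $\Delta$, on a space of size
$h^{j-1}$. Put $B^m=A\ot_RP^m$. The image of $H_k(B^m)\to H_k(B^{2^{k+2}m})$ has size $h^{j-1}h_L(t)$.

The complex $B^m$ is spanned by the multihomogeneous tensors $z[x_1|\dots|x_q]$ with $z\in A$,
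$x_l\in R_+$ and $b:=\sum\deg x_l\leq m$. For $\emptyset\neq J\subset\{1,\dots,j\}$, let $U^m_J$ be the
span of those with
\[
b+\deg_iz\leq m\qquad\text{for all }i\in J.
\]
This is a subcomplex. Put $U^m=\sum_iU^m_{\{i\}}\subset B^m$.

Pick $i\in J$, and let $A^0$ be as in Lemma \ref{lem:triangular}. The bar complex of the free module $A$
has the usual homotopy
\[
y\Delta(x)[x_1|\dots|x_q]\mapsto y[x-\epsilon(x)|x_1|\dots|x_q],\qquad y\in A^0,\ x\in R,
\]
between the identity and the projection onto $A^0$ in position $0$. By Lemma \ref{lem:triangular}, $z$ is a sum
of terms $y\Delta(x)$ with $\deg x+\deg_ly\leq\deg_iz+\deg_lz$ for all $l$. So the homotopy
maps $U^m_J$ into $U^{2m}_J$. Therefore $H_q(U^m_J)\to H_q(U^{2m}_J)$ is zero for $q>0$, and its image has
size at most $h^{j-1}$ for $q=0$.

The $U^m_J$ are sums of multihomogeneous components, so their \v Cech complex resolves $U^m$.
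This gives a natural filtration $0=\cF_{-1}\subset\cF_0\subset\dots\subset\cF_k=H_k(U^m)$, in which
$\cF_s/\cF_{s-1}$ is a subquotient of $\bigoplus_{|J|=s+1}H_{k-s}(U^m_J)$.
When $m$ is doubled, $\cF_s$ is sent into $\cF_{s-1}$ for $s<k$, and the image of $\cF_k/\cF_{k-1}$ has
size at most $j^{k+1}h^{j-1}$. Doubling $k+1$ times, we see that the image of
$H_k(U^{2m})\to H_k(U^{2^{k+2}m})$ has size at most $j^{k+1}h^{j-1}$.

Finally, $B^m_k/(B^m_k\cap U^{2m})$ is spanned by tensors with $\deg_iz>m$ for all $i$. Its size is
at most $((1-p)h)^jh^k$. This bounds the size of the space of $k$-cycles of $B^m$ modulo those lying in $U^{2m}$.
Add the two bounds and divide by $h^{j-1}$.
\end{proof}

\begin{definition}
Let $0<\eps<1$ and $1<n\leq N$. The pair $(n,N)$ is \emph{$\eps$-calm} if
\[
h(N^{-\eps/N})\leq N^\eps\,r(\eps n).
\]
\end{definition}

This condition becomes stronger when $\eps$ or $n$ decreases.

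\begin{lemma}\label{lem:small}
Given $s\in\N_0$ and $\lambda\geq1$, the following holds for all small $\eps$. If $(n,N)$ is $\eps$-calm and
$n$ is large, then $I^{\eps n}\to I^n$ factors in $\cD$ through a complex $Y$ such that:
\begin{enumerate}[leftmargin=*,label=\rm(\alph*)]
\item $H_i(Y)=0$ for $i\leq0$;
\item for $1\leq i\leq s$, $H_i(Y)$ is an $\cH$-submodule of $H_i(P^{m_i})$ for some $m_i\in[\eps n,n]$,
its map to $H_i(P^n)$ is the natural one, and $\dim H_i(Y)_{\leq\lambda N}\leq\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\colon X\to X'$ be a morphism with cone $Q$, and let $X''$ be the fibre of $X'\to\tau_{\leq i}Q$.
Then $f$ factors through $X''$. The homology $H_k(X'')$ is $H_k(X)$ for $k<i$, is $\im H_i(f)$ for $k=i$,
and is $H_k(X')$ for $k>i$.

Put $m_i=2^{(s+2)(i-s)}n$; we may assume $m_0\geq\eps n\geq g$. Let $Y_0=I^{m_0}$, and obtain $Y_i$ by applying this
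construction in position $i$ to $Y_{i-1}\to I^{m_i}$. Then $Y=Y_s$ satisfies (a), and $H_i(Y)$ is the image
of $H_i(P^{m_{i-1}})\to H_i(P^{m_i})$ for $1\leq i\leq s$.

Apply Proposition \ref{prop:nerve} with $m=m_{i-1}$ and $t=N^{-\eps/N}$. Calmness gives
$p\geq t^mr(m)/h(t)\geq N^{-2\eps}$. Also $\log h(t)=O(\log N)$. So some $j=O(N^{2\eps}\log N)$ makes
the second summand at most $1$. Hence, for large $N$,
\[
\dim H_i(Y)_{\leq\lambda N}\leq t^{-\lambda N}(j^{s+1}+1)\leq N^{\eps(\lambda+3s+3)}.\qedhere
\]
\end{proof}

\subsection{Vanishing of the obstructions}

\begin{lemma}\label{lem:high}
Assume $(V_i)$ for all $i<d$. There is $\lambda$ such that the following holds for large $N$.
Let $Y\in\cD$ have $H_i(Y)=0$ for $i\leq0$. Suppose that, for $1\leq i\leq d$, $H_i(Y)$ is an $\N_0$-graded
$\cH$-module with $\dim H_i(Y)_{\leq\lambda N}\leq\sqrt N$. Then every morphism
$\varphi\colon Y\to R(e)[d]$ with $e\leq N$ factors through a complex whose homology lives in degrees $>N$.
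\end{lemma}

\begin{proof}
Let $C'$ be as in Lemma \ref{lem:VL} for all $i<d$. Put $N_i=(2C')^iN$ and $\lambda=(2C')^d$.
By descending induction on $i$ we factor $\varphi$ through a complex $Y^{(i)}$ with
$H_k(Y^{(i)})=H_k(Y)$ for $k\leq i$, and with $H_k(Y^{(i)})$ in degrees $>N_i$ for $k>i$.
We start from $Y^{(d)}=\tau_{\leq d}Y$, and $Y^{(0)}$ is the complex we want.

Let $i\geq1$ and $s=2N_{i-1}$. By the dimension bound, $H_i(Y)$ vanishes in $g$ consecutive degrees of the
interval $(N_{i-1},s]$. Since $\cH$ is generated in degrees $\leq g$, the part $L$ of $H_i(Y)$ below this gap
is a finite-dimensional $\cH$-submodule. The quotient $H_i(Y)/L$ lives in degrees $>N_{i-1}$.

The morphism $P_L^{N_i}[i]\to L[i]\to H_i(Y)[i]$ lifts to $\tau_{\geq i}Y^{(i)}$, because the obstruction vanishes
by \eqref{eq:orthogonal}. We get $f\colon P^{N_i}_L[i]\to Y^{(i)}$. Since $d-i<d$ and $N_i=C's$,
Lemma \ref{lem:VL} shows that the composite of $f$ with $Y^{(i)}\to R(e)[d]$ vanishes on $P^s_L[i]$.
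So $\varphi$ factors through the cone $Y^{(i-1)}$ of $P^s_L[i]\to Y^{(i)}$.
This cone has the required homology, because $P^s_L\to L$ is a quasi-isomorphism in degrees $\leq s$.
\end{proof}

\begin{prop}\label{prop:extension}
Assume $(V_i)$ for all $i<d$. The following holds for all small $\eps$. If $(n,N)$ is $\eps$-calm,
$n$ is large and $e\leq N$, then $E^d_n(e)$ and $E^d_N(e)$ have the same image in $E^d_{\eps n}(e)$.
\end{prop}

\begin{proof}
Let $c\in E^d_n(e)$ and $W=P^N/P^{\eps n}$. The obstruction to extending $c|_{P^{\eps n}}$ to $P^N$ is the
composite $W[-1]\to P^{\eps n}\to R(e)[d]$. The first arrow lifts to $I^{\eps n}$, since $P^{\eps n}\to\ku$
extends to $P^N$. By Lemmas \ref{lem:small} and \ref{lem:high}, the morphism
$I^{\eps n}\to I^n\to R(e)[d]$ factors through a complex with homology in degrees $>N$.
So the obstruction is zero by \eqref{eq:orthogonal}.
\end{proof}

\section{Growth and depth}\label{sec:growth}

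\subsection{The lower bound}

\begin{lemma}\label{lem:socle}
Let $j\geq1$, $a\geq0$, and $m=u_j\geq u_{j-1}\geq\dots\geq u_0\geq1$. Suppose that
$E^i_{u_{i+1}}(e)\to E^i_{u_i}(e)$ is zero for all $i<j$ and $e\leq ja$. Then
\[
r(a)^j\,r(m)\leq r(ja+m)\,\big(r(a)-r(a-2m)\big)^j.
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:koszul}, and first show that the socle of the $R$-module $M$ lives in degrees $>ja-m$.
A socle element $z$ of degree $e\leq ja-m$ defines a morphism $P^m\to\ku\to M(e)\simeq Z_\bullet(e)$.
Since $Z_j(e)$ lives in degrees $>m$, this morphism lifts to the subcomplex with terms $Z_{j-1}(e),\dots,Z_0(e)$.
For $i<j$, the module $Z_i(e)$ is a sum of modules $R(e')$ with $e'\leq e$. So every morphism
$P^{u_{i+1}}\to Z_i(e)[i]$ vanishes on $P^{u_i}$. Restricting successively, we remove the terms one at a time.
Thus the morphism vanishes on $P^{u_0}$, and $z=0$.

It follows that the right $\cH$-module $M^*$ is generated over $R$ by its part $G$ of degrees $<m-ja$.
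The right $R$-module $F=M^*\ot R$ is free on $M^*\ot1$. For homogeneous $\mu\in M^*$ and $x\in R_+$, the element
$(\mu\ot y)x$ equals $\mu x\ot y$ plus terms whose first factor has smaller degree. By induction on that degree,
$G\ot R$ spans $F/FR_+$. So $F$ has a homogeneous basis of $\dim M=r(a)^j$ elements of $G\ot R$.
They have degree $\leq0$, so their second factors have degree $\leq ja$.

Multiply them by a basis of $\bigoplus_{k\leq m}R_k$. We obtain $r(a)^jr(m)$ linearly independent tensors,
with first factors of degree $<2m-ja$ and second factors of degree $\leq ja+m$.
It remains to observe that $\dim M_{>ja-2m}\leq(r(a)-r(a-2m))^j$.
\end{proof}

\begin{prop}\label{prop:lower}
If $(V_i)$ holds for all $i<j$, then $j\leq\liminf_{n}\frac{\log r(n)}{\log n}$.
\end{prop}

\begin{proof}
Let $j\geq1$. Choose $C$ as in $(V_i)$ and $\eps$ as in Proposition \ref{prop:extension}, for all $i<j$.
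Let $\beta$ exceed the lower limit, and take $\delta>0$ with $\beta\delta<\eps$.
There are arbitrarily large $u$ with
\begin{equation}\label{eq:good-scale}
r(u^{1+\delta})\leq u^{\beta\delta}r(u),
\end{equation}
for otherwise $r(u)/u^\beta$ would be bounded away from $0$. Put $n=u/\eps$ and $N=u^{1+\delta}/\log u$.
The terms of degree $>N\log u$ contribute $o(1)$ to $h(N^{-\eps/N})$. So $(n,N)$ is $\eps$-calm for large $u$, and
so is $(v,N)$ for $n\leq v\leq N$. By Proposition \ref{prop:extension} and $(V_i)$, the map
$E^i_v(e)\to E^i_{\eps v}(e)$ is zero whenever $i<j$, $n\leq v\leq N/C$ and $e\leq N/C$.

Hence Lemma \ref{lem:socle} applies with $u_i=\eps^{-i}n$, $m=u_j$, and any $a\leq N/(Cj)$. Since
$\log r(N)=O(\log N)$, one such $a$ satisfies $1-r(a-2m)/r(a)=O(n\log N/N)$.
Thus there is a constant $c>0$ with
\[
u^{\beta\delta}\overset{\eqref{eq:good-scale}}{\geq}\frac{r(ja+m)}{r(m)}\geq
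\Big(\frac{c\,u^\delta}{\log^2u}\Big)^j.
\]
Letting $u\to\infty$ gives $j\leq\beta$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
Suppose that a $d$-class persists on $[n,N]$. Let $n\leq m\leq N/8$ and $0<t<1$. Assume that $t^ar(a)<1$
whenever $da>N-8m$. Then
\[
r(m)\leq r(3n)\Big(\frac{6dm}{n}\,t^{-6m}\Big)^d,
\]
where the last factor is $1$ if $d=0$.
\end{prop}

\begin{proof}
We claim that for $a\geq0$ with $da\leq N-8m$, and with $M$, $Z_d$ as in \eqref{eq:koszul} for $j=d$,
\begin{equation}\label{eq:corner}
w\cdot r(m)\leq r(3n)\cdot\dim(Z_d)_{\leq da+m+4n},\qquad w:=\sum_{b\geq da-n}\dim M_b.
\end{equation}

As $E^d_n(e)=0$ for $e<-n$, the hypothesis gives $e\in[-n,n]$ and $c\in\Ext^d_R(\ku,R_{\leq N-n})_e$
whose image in $\Ext^d_R(\ku,R_{\leq2n})$ is non-zero. Put $N'=N-n-da\geq3n$.
Let $\mu_1,\dots,\mu_w$ be a homogeneous basis of the part of $M^\vee$ of degrees $\leq n-da$, with
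$\deg\mu_i=-b_i$. They are part of a basis of the free module $F=M^\vee\ot R$.

By \eqref{eq:sandwich}, $x\mapsto x\cdot(\mu_i\ot1)$ induces a map $R_{\leq N-n}\to M^\vee\ot R_{\leq N'}$.
By \eqref{eq:adjunction} it sends $c$ to a class $c_i\in\Ext^d_R(M,R_{\leq N'})$, of degree $e-b_i$.
The module $M^\vee\ot R_{\leq3n}$ maps onto $F_{\leq3n-da}$, and the latter maps onto
$\bigoplus_iR_{\leq2n}\,\mu_i$. So the $c_i$ remain linearly independent in $\Ext^d_R(M,R_{\leq3n})$.
The resolution \eqref{eq:koszul} gives a natural surjection $\Hom_R(Z_d,-)\to\Ext^d_R(M,-)$.
We obtain maps $\varphi_i\colon Z_d\to R_{\leq N'}$ of degree $e-b_i$, which are linearly independent modulo $R_{>3n}$.

Let $F_1\to Z_d$ be a minimal free cover. Lift $(\varphi_i)$ to $\varphi\colon F_1\to\bigoplus_iR(e-b_i)$.
Since $e-b_i\leq2n-da$, the map $\varphi$ factors through $Z_d$ in degrees $\leq N-3n$. Hence
\begin{equation}\label{eq:rank}
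\dim(\im\varphi)_k\leq\dim(Z_d)_k\qquad\text{for }k\leq da+m+4n.
\end{equation}

Let $X=(R_{\leq3n})^*$, a right $\cH$-module in degrees $[-3n,0]$. Compose $X\ot_R\varphi$ with evaluation at $1$ in
each of the $w$ summands. The result is surjective, by the independence of the $\varphi_i$. So the image of
$X\ot_R\varphi$ has dimension at least $w$ in degrees $\leq da+n$.

Now consider the right module $X\ot R$. It is free on $X$, so the image of $(X\ot R)\ot_R\varphi$ has Hilbert series
$h_Xh_{\im\varphi}$. It is also filtered by the submodules $X\ot R_{>k}$, whose factors $X\ot R_k$ are sums of shifted
copies of $X$. The rank of a filtered map is at least that of its associated graded map. Therefore
\[
h\cdot h_{\im(X\ot_R\varphi)}\leq h_X\cdot h_{\im\varphi}\qquad\text{coefficientwise}.
\]
Summing the coefficients in degrees $\leq da+n+m$ and using \eqref{eq:rank}, we get \eqref{eq:corner}.

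If $d=0$, then $M=Z_0=\ku$ and we are done. Otherwise put $v=n/d$ and $\sigma_k=r(kv)-r((k-1)v)$ for $k\geq0$.
Choose $k$ maximizing $\sigma_kt^{kv}$, and let $a=kv$. Then $t^ar(a)\geq\sigma_0=1$, so $da\leq N-8m$.
Let $q=\lceil(m+4n)/v\rceil$, so that $qv\leq6m$. We have $w\geq\sigma_k^d$ and
\[
\dim(Z_d)_{\leq da+m+4n}\leq(\sigma_{k+1}+\dots+\sigma_{k+q})^d\leq(q\,t^{-6m}\sigma_k)^d.
\]
The statement now follows from \eqref{eq:corner}.
\end{proof}

\subsection{Persistence implies calmness}

\begin{prop}\label{prop:calm}
Given $d$ and $\eps$, there is $\lambda$ with the following property. If a $d$-class persists on $[n,N]$ and
$N\geq\lambda n$, then $(N,2N)$ is $\eps$-calm.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $N/n\to\infty$. By Proposition \ref{prop:zero-free},
$\log h$ has a holomorphic branch on the unit disc with $\log h(0)=0$. Consider the functions
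\[
\Lambda_N(\xi)=\frac{\log h(N^{-\xi/N})}{\log N}\quad(\operatorname{Re}\xi>0),\qquad
\phi_N(y)=\frac{\log r(yN)}{\log N}\quad(y>0).
\]
By polynomial growth the $\operatorname{Re}\Lambda_N$ are locally uniformly bounded above, and $\Lambda_N(1)\geq0$.
So the $\Lambda_N$ form a normal family. The $\phi_N$ are non-decreasing and locally uniformly bounded.
After passing to a subsequence, $\Lambda_N$ converges to a holomorphic function $\Lambda$, and $\phi_N$ converges
pointwise to a non-decreasing function $\phi$ with values in $[0,D]$. Let $\phi_0=\lim_{y\to0}\phi(y)$.

Let $0<\eta\leq y\leq1/16$. For large $N$ a $d$-class persists on $[\eta N,N]$. Take $m=yN$ and $t=N^{-A/N}$,
where $A=2dD+1$. If $N$ is large, then $t^ar(a)<1$ whenever $da>N/2$. So Proposition \ref{prop:upper} gives
$\phi(y)\leq\phi(3\eta)+6Ady$. Let $\eta\to0$. Since $\phi$ is bounded, there is $\Gamma$ such that
\[
\phi(y)\leq\phi_0+\Gamma y\qquad\text{for all }y>0.
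\]
For real $\xi>0$ and any $\eta>0$ we have
\[
N^{-\xi\eta}r(\eta N)\leq h(N^{-\xi/N})\leq\sum_{k\geq0}N^{-\xi k\eta}\,r\big((k+1)\eta N\big).
\]
The terms with $\xi k\eta>D+1$ contribute $o(1)$. For $\xi>\Gamma$ it follows that
$\phi_0-\xi\eta\leq\Lambda(\xi)\leq\phi_0+\Gamma\eta$, and so $\Lambda(\xi)=\phi_0$.
By the identity theorem, $\Lambda$ is constant.

In particular $\Lambda(\eps/2)=\phi_0\leq\phi(\eps)$. Since $(2N)^{-\eps/(2N)}\leq N^{-\eps/(2N)}$, the pair $(N,2N)$
is $\eps$-calm for large $N$ in the sequence. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:braided}}\label{subsec:proof}
By Proposition \ref{prop:lower} there is a least $d$ for which $(V_d)$ fails, and $r(n)\geq n^{d-o(1)}$.

\begin{step}\label{step:depth}
$\depth R=d$ and $r(m)=O(m^d)$.
\end{step}

Take $\eps$ from Proposition \ref{prop:extension}, and then $\lambda$ from Proposition \ref{prop:calm}.
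As $(V_d)$ fails, there are $n\geq1$, $e\leq n$ and $N$ such that $E^d_N(e)\to E^d_n(e)$ is non-zero, with $N/n$ as large as
we wish. In particular we may assume that $N$ is large, $N\geq\lambda n$ and $\eps N\geq n$. Then $(N,2N)$ is
$\eps$-calm, so $E^d_{2N}(e)\to E^d_n(e)$ is non-zero by Proposition \ref{prop:extension}.

By induction the same holds for $2^kN$, for all $k$. All these spaces are finite-dimensional, so there is
$c\in\Ext^d_R(\ku,R)_e$ whose restriction to $P^n$ is non-zero. Together with $(V_i)$ for $i<d$, this gives
$\depth R=d$. Given $m\geq n$, apply Proposition \ref{prop:upper} with $t=\exp(-1/m)$ and $N$ large enough.
It yields $r(m)=O(m^d)$.

\begin{step}\label{step:FP}
Part \ref{item:FP} holds.
\end{step}

Let $F_\bullet\to\ku$ be the minimal free resolution. It is a direct summand of the bar resolution with contractible
complement. So $P^m$ is homotopy equivalent, compatibly in $m$, to the part of $F_\bullet$ generated in
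degrees $\leq m$.

Suppose that $F_0,\dots,F_i$ are finitely generated and $F_{i+1}$ is not. Then $i\geq1$.
Let $\Omega=\ker(F_i\to F_{i-1})$. For large $m$ we have $H_k(I^m)=0$ for $k<i$, and $H_i(I^m)$ is the quotient of
$\Omega$ by the submodule generated in degrees $\leq m$. In particular the maps between these $H_i$ are surjective.

The module $\Omega$ has minimal generators of arbitrarily large degree $b$. For such $b$, the space
$L=H_i(I^{b-1})_{\leq b}$ is a non-zero $\cH$-module concentrated in degree $b$. In the derived category of graded
$\cH$-modules we have morphisms
\[
\ku[-1]\xrightarrow{\ \partial\ }I^{b/2}\xrightarrow{\ \pi\ }L[i],
\]
where $\partial$ is the connecting morphism and $\pi$ is surjective on $H_i$. The tensor product is a bifunctor, so
\[
(L\ot c)\circ\pi\partial=\pm(\pi\partial\ot R(e))\circ c=0,
\]
because $\Ext^{i+1}_R(R,L\ot R)=0$. Hence $(L\ot c)\circ\pi$ extends to $P^{b/2}$.
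But $L\ot R(e)$ lives in degrees $\geq b-e>b/2$. By \eqref{eq:orthogonal}, $(L\ot c)\circ\pi=0$.

We know that $n^{d-o(1)}\leq r(n)=O(n^d)$. So for any $\eps$, the pair $(b/2,2b)$ is $\eps$-calm when $b$ is large.
Let $Y\to I^{b/2}$ be given by Lemma \ref{lem:small}, with $s=i+d$ and with $\lambda$ from Lemma \ref{lem:high}.
Then $H_k(Y)=0$ for $k<i$, and $H_i(Y)\to L$ is a surjection of $\cH$-modules. Therefore the cone of $Y[-i]\to L$
satisfies the hypotheses of Lemma \ref{lem:high} with $N=2b$.

The morphism $L\ot c\colon L\to L\ot R(e)[d]$ factors through this cone, and $L\ot R(e)$ is a sum of copies of
$R(e-b)$. By Lemma \ref{lem:high} and \eqref{eq:orthogonal}, $L\ot c$ vanishes on $P^{2b}_L$.
Put $Z=R(e)_{\leq b}$. By \eqref{eq:truncation} and \eqref{eq:adjunction}, the image of $c$ in $\Ext^d_R(\ku,Z)$ is killed by
the coevaluation $Z\to L^\vee\ot L\ot Z$. This map is split injective by \eqref{eq:free}, since $L^\vee\ot L$ is
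concentrated in degree $0$. Thus $c$ vanishes on $P^b$, contrary to Step \ref{step:depth}.

\begin{step}
There is $\eta>0$ such that $r(u)\geq\eta u^d$ for all $u\geq1$.
\end{step}

We may assume $d\geq1$. By Step \ref{step:FP} there is $m$ with $E^i_m(e')=\Ext^i_R(\ku,R)_{e'}=0$ for all $i<d$ and all
$e'$. So Lemma \ref{lem:socle} applies with $j=d$, all $u_i=m$, and every $a$.

Suppose that $r(u)\leq\eta u^d$ for some $u\geq16dm$. For $0\leq a\leq u/(2d)$ the lemma gives
$r(a-2m)\leq(1-\eta^{-1/d}/u)\,r(a)$. Using this repeatedly, we find
\[
r\Big(\frac u{4d}\Big)\leq\exp\Big(-\frac{\eta^{-1/d}}{16dm}\Big)\,\eta u^d\leq\eta\Big(\frac u{4d}\Big)^d,
\]
provided that $\eta$ is small in terms of $d$ and $m$. By iteration the inequality $r(u)\leq\eta u^d$ holds for some
$u<16dm$. This is absurd if $\eta<(16dm)^{-d}$. The theorem is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:nichols}]
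Theorem \ref{thm:braided} applies directly to pre-Nichols algebras. A post-Nichols algebra $\mathcal E$ is the union of the
graded Hopf subalgebras generated by $\mathcal E_1\oplus\dots\oplus\mathcal E_n$. This module is tame, because
$\mathcal E_k\subset V^{\ot k}$. So $\GK\mathcal E$ is a supremum of elements of $\N_0\cup\{\infty\}$.
\end{proof}

\section{Hopf algebras}\label{sec:hopf}

In this section graded components are not assumed finite-dimensional.

\subsection{Local finiteness}

\begin{lemma}\label{lem:milnor}
Let $K$ be an affine Hopf algebra, and let $R$ be a connected graded Hopf algebra in $\ydk$ with $\GK R\#K<\infty$.
Then $R$ is the union of its finite-dimensional graded Yetter--Drinfeld submodules.
\end{lemma}

\begin{proof}
We show by induction on $n\geq1$ that $K$ acts locally finitely on $R_n$. By the inductive hypothesis it does so on
$R'=(R_+^2)_n$. Let $C\ni1$ be a finite-dimensional subcoalgebra generating $K$, and let $X_0\subset R_n$ be a
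finite-dimensional subcomodule. The spaces $X_i=C^i\cdot X_0$ are subcomodules, with union $X=K\cdot X_0$.

If the chain $X_i+R'$ stabilizes, then $X\cap R'$ has finite codimension in $X$. It is then a finitely generated
$K$-module, since $K$ is affine. Being locally finite, it is finite-dimensional, and so is $X$.

Otherwise there are $x_i\in X_i\setminus(X_{i-1}+R')$ for all $i\geq1$. We claim that the $2^s$ products
$x_1^{e_1}\cdots x_s^{e_s}$, $e_i\in\{0,1\}$, are linearly independent. The space
\[
Z=X_{s-1}+R'+\sum_{k\neq n}R_k
\]
is a subalgebra and a subcomodule. So $B=\{y\in R:\Delta(y)\in R\ot Z\}$ is a subalgebra, and it contains
$x_1,\dots,x_{s-1}$. For $y\in B$ we have $\Delta(yx_s)\equiv y\ot x_s$ modulo $R\ot Z$, and $x_s\notin Z$.
Hence $y'+yx_s=0$ with $y,y'\in B$ forces $y=y'=0$. The claim follows by induction on $s$.

In $R\#K$ we have $x_i\in C^iX_0\Ss(C)^i$. So the $2^s$ products lie in $(C+X_0+\Ss(C))^{s(s+2)}$.
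This contradicts $\GK R\#K<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hopf}}
Let $C\ni1$ be a finite-dimensional subcoalgebra generating $H$, with coradical filtration $(C_n)$. Every simple
$H$-comodule is a subquotient of a tensor product of simple $C$-comodules. Hence $K=\ku\langle C_0\rangle$ is affine.
It is a Hopf subalgebra with bijective antipode, as $\Ss$ permutes the simple subcoalgebras.

The usual diagram of $H$ need not be affine, so we use another filtration. Put
\[
\cF_n=\sum_{n_1+\dots+n_s\leq n}KC_{n_1}K\cdots KC_{n_s}K.
\]
This is an exhaustive algebra and coalgebra filtration with $\cF_0=K$. So $\gr H$ is a graded bialgebra whose component of
degree $0$ is the Hopf algebra $K$. Therefore $\gr H=R\#K$ for a connected graded Hopf algebra $R$ in $\ydk$.

By \cite[Lemma 6.5]{KL}, $\GK\gr H<\infty$. The algebra $\gr H$ is generated by $K$ and finitely many elements.
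By Lemma \ref{lem:milnor}, $R$ is generated by a finite-dimensional graded Yetter--Drinfeld submodule $V\subset R_+$.
It is tame because $\GK K<\infty$. Thus Theorem \ref{thm:braided} applies. Let $d=\GK R$ and $r(n)=\dim R_{\leq n}$.

Choose a linear lifting $v\mapsto\widetilde v$ of $V$ to $H$ which sends $V_n$ into $\cF_n$. Consider words in a basis of
$C_0$ and the lifts of a homogeneous basis of $V$. The words of degree $\leq n$ span $\cF_n$.
By Theorem \ref{thm:braided}\ref{item:FP}, $R$ is defined on $V$ by finitely many homogeneous relations $\rho$.
For letters $x\in C_0$ and $\widetilde v$, and for each $\rho$, the elements
\begin{equation}\label{eq:relations}
x\widetilde v-\widetilde{(x_{(1)}\cdot v)}\,x_{(2)},\qquad\rho(\widetilde V)
\end{equation}
are linear combinations of words of smaller degree. Fix such expressions, and let $A\geq1$ bound the number of letters from
$C_0$ in the finitely many words that occur. Give weight $1$ to the letters from $C_0$, and weight $A\deg v$ to
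$\widetilde v$. Rewriting by means of \eqref{eq:relations} does not increase the weight.

Let $\mathbb B$ be a set of words in the $\widetilde v$ that lifts a basis of $R$. Looking at $\gr H$, we see that
$\mathbb B$ is a basis of the right $K$-module $H$. Let $W_n$ be the span of the words of weight $\leq n$.
By induction on the degree of a word,
\[
W_n\subset\bigoplus_{b\in\mathbb B,\ \deg b\leq n}b\,C_0^n\subset W_{(A+1)n}.
\]
The middle term has dimension $r(n)\dim C_0^n$. By Theorem \ref{thm:braided}\ref{item:growth} we conclude that
$\GK H=d+\GK K$. \qed

\begin{proof}[Proof of Corollary \ref{cor:pointed}]
Let $C\subset H$ be a finite-dimensional subcoalgebra. In each of the three cases, $C_0$ lies in an affine Hopf subalgebra $K'$
of the Hopf coradical of $H$. The bialgebra $H'$ generated by $K'$ and $C$ has its coradical inside $K'$. So $H'$ is a Hopf
subalgebra with bijective antipode, by \cite[Lemma 5.2.10]{Mo} applied to $H'$ and to its co-opposite.

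If $\GK H'<\infty$, its Hopf coradical is affine, and it is a group algebra, finite-dimensional or commutative.
So the Hopf coradical has integer $\GK$; for group algebras we use \cite{Gr,Ba,Gui}. By Theorem \ref{thm:hopf},
$\GK H'$ is an integer. Finally, $\GK H$ is the supremum of the $\GK H'$.
\end{proof}

\section{On the open cases}\label{sec:open}

\subsection{Hopf algebras generated by the coradical}
By Theorem \ref{thm:hopf}, what remains of Question \ref{q:integer} in the affine case is the following.

\begin{question}
Is $\GK K$ an integer or infinite for every affine Hopf algebra $K$ generated by its coradical?
\end{question}

\subsection{Braidings that are not tame}
Tameness costs nothing in Theorem \ref{thm:hopf}, and enters Theorem \ref{thm:braided} only through Proposition
\ref{prop:zero-free}. So Theorem \ref{thm:braided} holds for every affine $R$ of finite $\GK$ whose Hilbert series has no zeros
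in the open unit disc. Such zeros do occur for general $K$: there are Nichols algebras of Hecke type with Hilbert series
$1+nt+t^2$, $n\geq3$ \cite{Gu}.

\begin{question}
Does Theorem \ref{thm:braided} hold for every affine connected graded braided Hopf algebra of finite $\GK$?
\end{question}

\subsection{Noetherianity}
Theorem \ref{thm:braided}\ref{item:FP} establishes, in the tame case, a finiteness property that the conjecture of \cite{AHV}
predicts. The conjecture itself would require a positive answer to the next question.

\begin{question}
Is every $R$ as in Theorem \ref{thm:braided} noetherian, at least when it is a post-Nichols algebra?
\end{question}

\end{document}
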